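\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\up}{^{\uparrow}}
\DeclareMathOperator{\rgt}{right}
\DeclareMathOperator{\poly}{poly}

\title{A Polynomial-Time $(4/3+\eps)$-Approximation for\\
Weighted Nonpreemptive Throughput Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
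\maketitle

\begin{abstract}
In weighted nonpreemptive throughput maximization, jobs with arbitrary
weights, processing times, and time windows compete for one machine, and we
seek a feasible schedule of maximum total weight. We give a randomized
$(4/3+\eps)$-approximation for every fixed $\eps>0$. Its running time is
polynomial in the binary input length, and it uses no resource augmentation.
This improves the factor $2+\eps$ obtained in 2000 by Berman and
DasGupta~\cite{BD00} and by Bar-Noy, Bar-Yehuda, Freund, Naor, and
Schieber~\cite{BBFNS01}. The recent improvements for throughput
maximization~\cite{AGTW26,TX26,CKKMOS26} all require unit weights.
\end{abstract}

\section{Introduction}\label{sec:intro}
When all jobs are worth the same, cutting the time horizon at a point costs
at most one unit. An algorithm can then afford to divide time into blocks
with constantly many jobs and to make a separate random choice in each block.
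Weights remove this option. One long job may be worth as much as the thousands
of short jobs it displaces, and each of those may in turn displace many still
lighter jobs. The decisions form a hierarchy of logarithmic depth, and a choice
near its top correlates everything below it. The task is to recover enough
independence inside such a hierarchy without enumerating its
superpolynomially many histories.

The input is a set $J$ of $n$ jobs. Job $j$ has a weight $w_j>0$, a processing
time $p_j>0$, and a window $[r_j,d_j)$; all data are integers written in
binary, and $N$ is the input length. A schedule runs some of the jobs in
pairwise disjoint intervals, job $j$ in an interval of length $p_j$ inside its
window. We write $\OPT$ for the largest total weight of a schedule.

\subsection{Result and comparison}
\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, weighted nonpreemptive throughput maximization on one
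machine has a randomized algorithm with running time $n^{O_\eps(1)}\poly(N)$
whose output is always feasible and has expected weight at least
$\OPT/(4/3+\eps)$.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lcc@{}}
\toprule
Result & Weights & Approximation factor\\
\midrule
Chuzhoy--Ostrovsky--Rabani~\cite{COR06} & Unit & $e/(e-1)+\eps$\\
Im--Li--Moseley~\cite{ILM20} & Unit & $1.551+\eps$\\
Armbruster et al.~\cite{AGTW26} & Unit & $4/3+\eps$\\
Tong--Xu~\cite{TX26} & Unit & $17/13+\eps$\\
Cherniavskii et al.~\cite{CKKMOS26} & Unit & $12/11+\eps$\\
\midrule
Bar-Noy--Guha--Naor--Schieber~\cite{BGNS01} & Arbitrary & $3$\\
Berman--DasGupta~\cite{BD00}, Bar-Noy et al.~\cite{BBFNS01} & Arbitrary & $2+\eps$\\
Theorem~\ref{thm:main} & Arbitrary & $4/3+\eps$\\
\bottomrule
\end{tabular}
\caption{Polynomial-time guarantees on one machine.}
\end{table}

Factors close to one are known for weighted jobs under additional assumptions:
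with speed $1+\eps$ in quasi-polynomial time~\cite{ILMT15}, and with
sufficiently many machines and a polynomially bounded horizon~\cite{ILM20}.
Theorem~\ref{thm:main} needs neither assumption. It concerns a single machine,
and it does not improve the factors known for unit weights. Its dependence on
$\eps$ is very large, and we do not optimize it.

\subsection{The two steps behind the improvement}
Split the horizon recursively into a binary tree of depth $O(\log n)$. Give
each job two \emph{copies}, located at the two ends of its window.

The first step shows that a nearly optimal schedule can be described by a
locally checkable labeling of this tree, with only $(\log\log n)^{O(1)}$ bits
per node. The local checks certify that the selected copies can all be
scheduled, even far from the ends of their windows. They miss just one
condition: a labeling may select both copies of a job. Labels this short cannot
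name one job, or even list the weight classes that occur below a node. We
obtain them by moving jobs into the slots of longer jobs, possibly of very
different weights, until few kinds of jobs and slots interact across each node.

The second step samples a labeling. Suppose that the two copies of a job are
selected with probabilities $x$ and $y$, where $x+y\le1$. Under independence
the job is covered with probability $x+y-xy\ge\frac34(x+y)$. Under perfect
correlation the factor falls to $\frac12$. A linear program that conditions on
all ancestors of each node provides the independence, but its size is
superpolynomial even for our labels. A program of polynomial size must forget
almost all ancestors, and forgetting can create new correlations.

We show that a suitable random pattern of forgetting is harmless. Consider the
depths at which the copies below a node were separated from their partners. If
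these depths are sparse, we can afford to remember the labels near them. If
they are numerous, then the few remembered labels cannot carry information
about more than a small fraction of them. In both cases we recover the factor
$\frac34-\eps$.

\subsection{Relation to previous techniques}
The view of a job as two boundary options, together with interchangeable
interior placements, comes from Armbruster, Grandoni, Tinguely, and
Wiese~\cite{AGTW26}, as does the resulting constant $3/4$. Tong and
Xu~\cite{TX26} and Cherniavskii, Koshelev, Kupavskii, Moiseev, Ozhegov, and
Shekhovtsov~\cite{CKKMOS26} let a job use the boundary slot of a longer job, and
they sample from local joint distributions. We use the former move to simplify
the optimum rather than to repair a sample. Our preprocessing starts from the
greedy charging argument of~\cite{COR06}.

The first step also uses linear grouping~\cite{FL81}, the binary merging
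schedule of Bentley and Saxe~\cite{BS80}, and the assignment rounding of Shmoys
and Tardos~\cite{ST93}. Top-down rounding of lifted programs~\cite{SA90} for
tree labelings appears in~\cite{GLL19,BLR25}, and sampling with bounded memory
along a tree decomposition appears in~\cite{CKR10}. Our variance and entropy
estimates are in the spirit of correlation rounding~\cite{BRS11,RT12}. The
contributions here are the short labels and the analysis of forgetting.

\paragraph{Organization.}
Section~\ref{sec:model} defines the labeling problem.
Sections~\ref{sec:structure} and~\ref{sec:sampling} carry out the two steps and
can be read independently. Section~\ref{sec:algorithm} proves the theorem. The
appendices contain the preprocessing and the choice of scales.

\section{Model and a labeling problem}\label{sec:model}
Assume that $1/\eps$ is a large integer. Constants in $O(\cdot)$ may depend on
$\eps$, except in $O(\eps)$, and $o(1)$ refers to $n\to\infty$. Instances with
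$n$ below a constant are solved by enumeration. Logarithms are binary. Put
\[
 h=\lceil\log n\rceil,\qquad \gamma=2^{-\lceil3\log h\rceil},\qquad
 \delta=\lceil\log h\rceil^{-2},\qquad g=(2/\eps)\log(1/\gamma).
\]
A quantity is \emph{moderate} if it is at most $h^{O(1)}$, and \emph{few} means
at most $(\log h)^{O(1)}$.

Delete the jobs that do not fit their windows, and then those of weight below
$\eps w_{\max}/n$. After scaling and rounding down, all weights are powers of
$1+\eps$ in $[1,n/\eps]$. This loses $O(\eps)\OPT$. Jobs of equal weight form a
\emph{class}, and there are $O(h)$ classes.

A job \emph{spans} an interval contained in its window. Job $j$ has a left copy
$j^-$ and a right copy $j^+$. An interval $[x,y)$ \emph{owns} $j^-$ if
$r_j\in(x,y]$, and it owns $j^+$ if $d_j\in[x,y)$.

\subsection{Layouts}
A \emph{time tree} is a complete binary tree of intervals of depth
$H=\Theta(h)$. Its root owns all copies, and the children of a node partition
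that node. The \emph{blocks} are the root and the nodes of depth congruent to
$H$ modulo $g$. They form levels $0,\dots,L$. The blocks one level below a
block $v$ are its \emph{sub-blocks}; there are at most $2^g$ of them, a moderate
number. The \emph{home} of a node is the lowest block containing it. Each block
$v$ comes with a moderate set $\cT(v)$ of time points, which includes the
endpoints of $v$ and the sets of the blocks above $v$.

A \emph{layout} gives each node $u$ a possibly empty \emph{live interval}
$I_u\subseteq u$ and $O(1)$ intervals called \emph{cells}. All their endpoints
lie in $\cT(v)$, where $v$ is the home of $u$. The cells of $u$ and the live
intervals of its children are disjoint subintervals of $I_u$. Each block $v$ is
either \emph{open}, with $I_v=v$, or \emph{closed}, with $I_v=\varnothing$. The
root is open. A schedule \emph{follows} the layout if each scheduled job runs in
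a cell that it spans.

\begin{lemma}[Preprocessing]\label{lem:pre}
In polynomial time one can construct $g$ candidates. Each consists of a time
tree, its sets $\cT(v)$, a number $\mu_0=O(h)\OPT$, and a set $J_0\subseteq J$
with $w(J_0)\le h^{O(1)}\OPT$. No leaf owns both copies of a job of $J_0$.
Write $\mu(u)=\mu_0/2^t$ for a node $u$ of depth $t$. For some candidate, a
schedule of jobs from $J_0$ of weight $(1-O(\eps))\OPT$ follows a layout and has
these properties.
\begin{enumerate}[label=(\roman*)]
\item In each open block $v$, the jobs that run in $v$ without spanning it have
total weight at most $\mu(v)$.
\item No closed block owns both copies of a scheduled job.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:pre}. From now on we use only jobs of $J_0$.

For a set $P$ of jobs, its \emph{$k$-quantiles} are the processing times of
ranks $\lceil i|P|/k\rceil$, $i=1,\dots,k$, in nondecreasing order.

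\begin{lemma}\label{lem:quantile}
Suppose that the jobs of $X\subseteq P$ run in an interval that they all span.
After at most $|P|/k$ of them are deleted, the others can be moved to distinct
executions of $X$, each at least as long as the job's processing time rounded up
to a $k$-quantile of $P$.
\end{lemma}
\begin{proof}
Let $m=\lfloor|P|/k\rfloor$. If $p$ rounds up to $\bar p$, at most $m$ jobs of
$P$ have processing time in $[p,\bar p)$. Sort $X$ by processing time, delete the
last $m$ jobs, and move every other job $m$ positions forward.
\end{proof}

Fix a moderate $k$ with $2^gHw(J_0)/k=o(\OPT)$. For a block $y$, let $\Theta(y)$
contain, for every class and every block $y'\supseteq y$, the $k$-quantiles of
the jobs of that class with a copy owned by $y'$. Let $\nu$ be the least power
of two above $2n/\delta$, and put
\[
 \cL(y)=\{\theta/2^i:\theta\in\Theta(y),\ 0\le i\le(L+1)\log\nu\}.
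\]
All these sets have size at most some moderate $M$. The points of $\cL(y)$ divide
$(0,\infty)$ into \emph{ranges}, open on the left. A range is \emph{narrow} if
it lies in $(\theta\nu^{-L-1},\theta]$ for some $\theta\in\Theta(y)$, and
\emph{wide} otherwise. The endpoints of a narrow range differ by a factor of at
most two.

Choose a constant $c\ge2$ with $2^{g(c-1)}\ge h^2M^2/\gamma^2$. For a block $v$
of level at least $c$, let $v\up$ be the block $c$ levels above it. A copy owned
by $v$ is \emph{old at $v$} if $v\up$ does not own the other copy of its job. No
copy is old at a level less than $c$. The \emph{type at $v$} of a job is the range
of $\cL(v\up)$ containing its processing time, together with its class if that
range is narrow. The type at $v$ determines the types at all higher blocks.

\subsection{Labels}
A \emph{bin} has a length $\theta$, an interval called its \emph{zone}, and a
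mode, \emph{single} or \emph{shared}. It stands for $\theta$ consecutive units of
machine time somewhere in the zone. A single bin takes one item of length at most
$\theta$. A shared bin takes items of length at most $\delta\theta$ and of total
length at most $(1-\delta)\theta$.

A \emph{list} at a node with home $v$ consists of few kinds of bins, with lengths
in $\cL(v)$ and zone endpoints in $\cT(v)$. Each kind has a multiplicity of the
form $\lceil(1+\gamma)^i\rceil\le n$. A \emph{state} of a node $u$ with home $v$
has four entries.
\begin{itemize}
\item A live interval $I_u$.
\item A \emph{demand list} $\cD_u$ of bins with zone $I_u$, which the subtree of
$u$ must provide. It is empty if $I_u$ is.
\item A \emph{credit list} $\cE_u$ of bins that the subtree of $u$ may fill.
\item A set $A_u$ of \emph{available} copies. It consists of the copies owned by
$u$ that are not old at $v$ or that satisfy one of few listed conditions. A
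condition is either ``left copy, type $\tau$ at $v$, and $d_j<e$'' or ``right
copy, type $\tau$ at $v$, and $r_j>e$'', where $e\in\cT(v)\cup\{\pm\infty\}$.
\end{itemize}
Both lists are empty at the root. A \emph{label} of $u$ specifies the states of
$u$ and its children, the cells of $u$, and a demand list for each cell. The bins
of a cell's list have that cell as their zone, and their total length is at most
its length. The intervals must satisfy the conditions of a layout, and
$A_{u'}\subseteq A_u$ must hold for each child $u'$. The copies in $A_u$ that are
available at no child are \emph{released} at $u$.

Each label defines a packing problem. Its \emph{receivers} are the bins of
$\cE_u$ and of the demand lists of the children and cells, with each multiplicity
$m$ raised to $\lfloor(1+\gamma)m\rfloor$. Its \emph{items} are the bins of
$\cD_u$, the bins of the children's credit lists, and the released copies. A copy
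of $j$ has length $p_j$ and zone $[r_j,d_j)$. An item may enter a receiver only if
its length is allowed by the receiver's mode and its zone contains the receiver's
zone. Items of $\cD_u$ may not enter receivers of $\cE_u$.

Consider the fractional assignments that respect the receivers' capacities,
assign every bin item fully, and assign each released copy to an extent of at most
one. The vectors of extents of the copies form the \emph{output polytope} of the
label. It is downward closed and has an explicit linear description of polynomial
size. We allow only labels with a nonempty output polytope. A labeling is
\emph{valid} if adjacent labels agree on their common state.

The bounds meant by ``few'' are those that Section~\ref{sec:structure} produces.
Thus each node has at most $2^b$ labels, for some $b=(\log h)^{O(1)}$, and they can
be enumerated in polynomial time.

The nodes owning a copy form a root--leaf path. Let $t_j$ be the depth of the
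lowest node owning both copies of $j$. A copy can be released only at a leaf or
when it is old at the home of the next node on its path. Hence it is released
strictly below depth $t_j$. In a valid labeling each copy $\kappa$ is released
exactly once. Given an output vector at every node, let $X_\kappa$ be the extent
of $\kappa$ and define the \emph{coverage} as
\begin{equation}\label{eq:coverage}
 \sum_j w_j\bigl(X_{j^-}+X_{j^+}-X_{j^-}X_{j^+}\bigr).
\end{equation}

\begin{lemma}[Realization]\label{lem:realize}
Given a valid labeling with outputs, one can sample in polynomial time a schedule
whose expected weight is at least $1-o(1)$ times the coverage.
\end{lemma}
\begin{proof}
Round the fractional assignment at each node independently, as in~\cite{ST93}.
That is, sort the content of each receiver by nonincreasing length, cut it into
portions of mass one, and write the fractional matching between items and portions
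as a convex combination of matchings. A sampled matching packs every bin item,
and it packs copy $\kappa$ with probability $X_\kappa$. A single receiver gets at
most one item. A shared receiver of length $\theta$ gets total length at most
$(1-\delta)\theta+\delta\theta$.

Place the bins of each cell's list consecutively in the cell. Every kind of
multiplicity $m$ in every list now occurs $m$ times as a placed or packed bin, and
$\lfloor(1+\gamma)m\rfloor$ times as a receiver. Identify the former with a
uniformly random subset of the latter, independently for each kind and list.

The chain of bins containing a packed copy climbs through credit lists and then
descends through demand lists to a cell. It meets at most $2H+2$ lists, each once,
and it breaks at each with probability at most $\gamma$. Lay out the contents of
placed bins recursively. Every placed item lies in its zone, so the placed copies
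have disjoint feasible executions. Keep one for each job. The two copies of a job
are packed at different nodes, hence independently. The claim follows from
$\gamma H=o(1)$.
\end{proof}

\section{Describing a schedule by short labels}\label{sec:structure}
\begin{proposition}\label{prop:witness}
For some candidate of Lemma~\ref{lem:pre}, there is a valid labeling with $0/1$
outputs that selects at most one copy of each job and has coverage
$(1-O(\eps))\OPT$.
\end{proposition}
We modify the schedule of Lemma~\ref{lem:pre}, losing $o(\OPT)$ in total. All
constructions in this section belong to the analysis. Call the nonempty live
intervals and the cells \emph{regions}. They form a tree in which the children of
$I_u$ are the cells of $u$ and the live intervals of the children of $u$. A
\emph{slot} is an occupied interval inside a cell, with a weight of at least one.
At first the slots are the executions of the jobs. Slots can always be permuted
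within their cell. The \emph{ratio} of a slot is its length divided by its weight.

\subsection{Rooms and units}
\begin{lemma}[Rooms]\label{lem:room}
Suppose that the slots in a region $I$ weigh at most $\Omega$, and that those of
weight at most $\gamma\Omega$ have total length $\Lambda$. By deleting slots of
weight at most $2\gamma\Omega$ in total, we can create an empty interval of length
at least $\gamma^2\Lambda$ inside a cell in $I$. The layout changes at most by
turning one emptied live interval into a cell.
\end{lemma}
\begin{proof}
At most $(H+2)/\gamma$ regions at or below $I$ contain weight exceeding
$\gamma\Omega$. Hence there are $O(H/\gamma)$ maximal regions at or below $I$ that
contain weight at most $\gamma\Omega$. In each cell outside these, make the slots
of weight at most $\gamma\Omega$ consecutive, and divide them greedily into groups
of weight in $(\gamma\Omega,2\gamma\Omega]$, with one lighter remainder. These
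$O(H/\gamma)\le\gamma^{-2}$ regions and groups cover length at least $\Lambda$.
Empty the longest one. If it is a live interval $I_u$, make it the only cell of
$u$ and remove all regions below it.
\end{proof}

\begin{lemma}[Units]\label{lem:units}
Let slots of total weight at most $\Omega\le\poly(n)$ be divided into moderately
many parts. Suppose that the ratios of the slots of weight at most $\gamma\Omega$
lie within a moderate factor of each other. After deleting weight $\gamma\Omega$,
we can group the slots into \emph{units}, each within one part, and the units into
few \emph{families}, with the following properties inside each family.
\begin{enumerate}[label=(\alph*)]
\item The weights of the units are within a factor two. Slots whose lengths are
within a factor two have weights within a factor four.
\item Let $\theta$ be the length of a slot of the family. If all slots of unit $U$
have length at most $\theta$ and all slots of unit $U'$ have length at least
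$\theta$, then the slots of $U'$ can be cut into bins of length $\theta$ that hold
a $1-O(\delta)$ fraction of the weight of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Classify the slots of weight at most $\gamma\Omega$ by part, by ratio, and by
length, using powers of $1+\delta$ for the last two. There are few ratio classes
and moderately many length classes. So the number $Q\ge1$ of combined classes is
moderate. Put $\xi=\gamma\Omega/Q$.

Each slot of weight above $\delta\xi$ is a unit by itself. Group these units by
weight, in powers of two, into $O(\log h)$ families. Both properties are immediate
for them.

In each combined class, divide the other slots into units of weight in
$[\xi,(1+\delta)\xi]$, and delete a remainder of weight less than $\xi$. Let $m$ be
least with $(1+\delta)^{m-1}\ge1/\delta$. Two units belong to the same family if
their ratio classes agree and their length classes agree modulo $m$. This gives
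few families, and (a) holds.

All units of such a family have total length $(1\pm O(\delta))\Lambda$ for a common
$\Lambda$, and $\theta=O(\delta\Lambda)$. Two lengths in the family differ by a
factor of at most $1+\delta$ or at least $1/\delta$. Thus $U'$ yields
$(1-O(\delta))\Lambda/\theta$ bins. Put the slots of $U$ of length at least
$\theta/(1+\delta)$ into single bins. Pack the others consecutively into shared
bins, all but one of which are filled to at least $(1-2\delta)\theta$. This takes
$(1+O(\delta))\Lambda/\theta$ bins. Discard the lightest surplus bins.
\end{proof}

\subsection{Few types of old copies}
For an open block $v$, let $B^-(v)$ be the set of jobs that run in $v$ and whose
left copy is owned by $v$ and old at $v$. Define $B^+(v)$ symmetrically. Both sets
are empty for a closed block. By Lemma~\ref{lem:pre}(i), they weigh at most
$\mu(v)$.

\begin{lemma}\label{lem:types}
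At a loss of $o(\OPT)$, and preserving (i) and (ii) of Lemma~\ref{lem:pre}, we may
assume that the jobs of $B^-(v)\cup B^+(v)$ have few types at $v$, for every $v$.
\end{lemma}
\begin{proof}
Process the blocks $y$ from the top down. Call the jobs in the sets $B^-(v)$ with
$v\up=y$ \emph{movable}; the sets $B^+(v)$ are treated symmetrically afterward. The
movable jobs weigh at most $\mu(y)$. A job of $B^-(v)$ spans all of $y$ to the right
of $v$, and we move it only there. It then spans every block that it enters, so (i)
is preserved, no set $B^\pm$ grows, and the job is never movable again. Creating a
room closes only emptied blocks, so it preserves (ii).

\paragraph{Rooms to the right.}
A \emph{batch} is a node $\log(1/\gamma)$ steps above the blocks $v$. In each batch
$u$ containing movable jobs, apply Lemma~\ref{lem:room} to $I_u$, with $\Omega$ the
larger of $\mu(u)$ and the weight in $I_u$. Every movable job weighs at most
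$\gamma\mu(u)$. Number the batches that still contain movable jobs from left to
right, and let $e_i$ be the length of the room in batch $i$. The movable jobs of
batch $i$ have total length at most $e_i/\gamma^2$.

Delete the movable jobs of the last batch. For the other batches put
$R_i=\max_{i'>i}e_{i'}$. A \emph{stretch} is a maximal run of batches with the same
$\lfloor\log R_i\rfloor$. Fix a stretch. Let $R$ be the value of $R_i$ at its last
batch; this is the length of the room in the very next batch. Move into that room
all movable jobs of the stretch with ratio at most $R/\mu(y)$. They fit, and
different stretches use different rooms.

Let $R'$ be the corresponding value for the preceding stretch, or $\infty$ if there
is none. The remaining movable jobs of the stretch have lengths in
\[
 \bigl(R/\mu(y),\ R'/\gamma^2\bigr].
\]
If this interval avoids $\cL(y)$, it lies in one range. That range is wide because
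$\mu(y)\ge1$, so the jobs have a single type. Different stretches have different
values of $\lfloor\log R\rfloor$. Hence each point of $\cL(y)$ lies in $O(h)$ of
these intervals, and only $O(hM)$ stretches remain to be treated.

\paragraph{Shifting along chains.}
In such a stretch, delete the movable jobs of the first batch. Every other batch
$u$, with index $i$, has $e_i\le R_{i-1}<2R$. Its movable jobs of ratio above
$2R/(\gamma^3\mu(u))$ therefore weigh at most $\gamma\mu(u)$; delete them too. The
remaining ratios lie within a moderate factor. Apply Lemma~\ref{lem:units}, with
$\Omega$ the sum of $\mu(u)$ over the stretch and with one part for each block $v$
and range.

Within a family, write $U\prec U'$ if $U'$ lies in a later block and in a higher
range than $U$. While the untouched units contain a chain of $1/\delta$ units,
delete the jobs of its last unit, and move each other unit into the slots of its
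successor by Lemma~\ref{lem:units}(b). This loses an $O(\delta)$ fraction of the
chain's weight. At the end, group the untouched units of each family by the length
of the longest chain ending at them. We obtain fewer than $1/\delta$ antichains.

In an antichain the ranges do not increase from one block to a later one. So at most
$M$ blocks contain two different ranges of it. Delete the movable jobs in these
blocks. In any other block, the antichain contributes one range, and hence $O(1)$
types by Lemma~\ref{lem:units}(a). Few types remain in each block.

\paragraph{The loss.}
We deleted the movable jobs of at most $h^2M^2/\gamma$ whole blocks $v$. By the
choice of $c$, they weigh at most $\gamma\mu(y)$. Apart from the chains, all other
losses are $O(\gamma)$ times the sum of $\mu(y)$ and the weight scheduled in $y$.
Each job takes part in at most one chain. The total loss is
$O(\gamma H(\mu_0+\OPT)+\delta\OPT)=o(\OPT)$.
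\end{proof}

We now fix the available sets. A left copy owned by $u$ is available at $u$ if, at
every block $v\supseteq u$ where it is old, its type occurs in $B^-(v)$. Right
copies are treated symmetrically. These sets have the required form. Indeed, an
available old left copy has one of few types at the home of $u$. Each such type
determines the higher blocks $v$ at which the test would fail. The copy is
available exactly if it is old at none of them, which is a condition $d_j<e$.

The \emph{market} of a scheduled job is the highest region that contains its
execution and that it spans. The parent of the market is a live interval $I_u$, and
we call $u$ the \emph{host}. The job does not span $I_u$, so $u$ owns one of its
copies. Choose such a copy. It is available at $u$, since the job runs in every
block containing $u$. It is therefore released at or below its host.

Apply Lemma~\ref{lem:quantile} to each class in each market, with the quantiles
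belonging to the home $v$ of the host. This loses $O(2^gHw(J_0)/k)=o(\OPT)$. Each
remaining job $j$ now has a slot in its market of length exactly
$\theta_j\in\Theta(v)$, where $\theta_j\ge p_j$.

\subsection{From the market to the copy}
The right to use a slot must travel through credit lists from the host to the node
where the chosen copy is released. We first arrange this for long distances, and
describe only left copies.

Let the home of the host have level $\ell_0$. Suppose that the chosen copy is still
available at a block $v$ of level $\ell_0+c+1$. We claim that it is old at $v$ and
that the market lies to the right of $v$. If $v\up$ were closed, the copy would be
old by (ii), and then unavailable because $B^-(v)=\varnothing$. So $v\up$ is an open
block of level $\ell_0+1$, and it is either contained in the market or disjoint from
it. The job does not span $v\up$. Hence the market lies to the right of $v\up$, which
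proves the claim.

From this block on, the job holds a \emph{ticket}. In a block $v$ of level $\ell$, a
ticket is a bin with zone $[\rgt(v),e)$, where $e$ is at most the holder's deadline.
If the holder's range is narrow, the ticket's length is the upper end of that range.
If the range is wide, the length is $\theta\nu^{-\ell}$, where $\theta$ is the least
point of $\Theta(v\up)$ above the range. In either case the holder fits.

We construct tickets from the top down. Each job that needs a ticket in $v$ arrives
with its ticket from the previous level, or with its slot. In the latter case we
regard the slot as a ticket, with $e$ the right end of the market and with
\emph{stamp} $\ell$. The arriving jobs have few types at $v$, and we treat each type
separately. For a positive integer $\ell$, let $\operatorname{low}(\ell)$ be the
largest power of two dividing $\ell$.

\emph{Wide type.} Every arriving ticket has length at least $\theta\nu^{-\ell+1}$.
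Take the one with the least $e$ and cut from it a new ticket for every job of the
type. They fit in shared mode because $\nu\ge2n/\delta$. Give them this $e$ and
stamp $\ell$.

\emph{Narrow type.} All jobs have the same weight, and each arriving ticket can be
shortened to the required length. Let $e_1\le\dots\le e_m$ be the endpoints of those
tickets with stamps in $(\ell-\operatorname{low}(\ell),\ell]$. If $m>1/\delta$, put
$q=\lfloor\delta m\rfloor$ and delete the holders of the first $q$ tickets. For
$i\le m-q$, give ticket $i$ to the holder of ticket $i+q$, and raise its endpoint to
$e_{q\lceil i/q\rceil}\le e_{i+q}$. Whatever the value of $m$, these tickets now have
$O(1/\delta)$ endpoints. Give them stamp $\ell$.

Every stamp present at level $\ell$ arises by zeroing some final bits of $\ell$, so
there are $O(\log h)$ stamps. The tickets with one stamp received it in one block,
where they had few endpoints. Thus each block has few kinds of tickets. The value
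$\operatorname{low}(\ell)$ increases between successive narrow steps that restamp a
given job. Each job therefore takes part in $O(\log h)$ of them, and the total loss is
$O(\delta\log h)\OPT=o(\OPT)$.

Remove the tickets and slots on which no surviving job depends. Redefine the weight
of a slot as the total weight of the jobs that depend on it. Deleting a slot will mean
deleting those jobs. The \emph{opening node} of a slot is the parent of the block where
it was turned into a ticket or, if this never happened, the node where the copy of its
job is released. It is at most $(c+1)g$ steps below the host.

\subsection{From the market to the cells}
We next process the regions from the top down and replace slots by bins of few
lengths. These bins become the slots of later steps, with the total weight of their
contents. Initially, stamp each slot with the depth of its market in the tree of
regions.

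Let $I$ be a region of depth $d\ge1$, and let $X$ be the set of slots in $I$ with
stamps in $(d-\operatorname{low}(d),d]$. They may be placed anywhere in $I$. Divide $X$
into a moderate number $Q$ of parts, so that the slots of a part have the same length
and the same stamp and, if that stamp is $d$, the same opening node. Let $\Omega$ be
the weight of all slots in $I$. Call a slot \emph{light} if it weighs at most
$\gamma\Omega$, and let $\Lambda$ be the total length of the light slots in $I$. Create
a room of length $\gamma^2\Lambda$ by Lemma~\ref{lem:room}.

The light slots of $X$ with ratio at most $\delta\gamma^2\Lambda/(4Q\Omega)$ have total
length $\Lambda'\le\delta\gamma^2\Lambda/(4Q)$. Let $\theta$ be the largest of their
lengths. Pack each part of them separately into bins of length $\theta$, using single
bins for slots longer than $\delta\theta$ and shared bins for the others. The bins have
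total length at most $\Lambda'/\delta+2\Lambda'+Q\theta\le\gamma^2\Lambda$, so we put
them into the room. The light slots of $X$ with ratio above $\Lambda/(\gamma\Omega)$
weigh at most $\gamma\Omega$, and we delete them.

Apply Lemma~\ref{lem:units} to the rest of $X$. Sort the $m$ units of a family by slot
length. If $m\le1/\delta$, make each slot a single bin. Otherwise put
$q=\lfloor\delta m\rfloor$ and delete the contents of the last $q$ units. Pack unit $i$
into the slots of unit $i+q$, using bins with the slot length of unit
$q\lceil i/q\rceil$. Give all new bins stamp $d$.

The new bins have few lengths, all of which were slot lengths before. Each bin holds
slots of a single part. The step loses $O(\gamma\Omega+\delta w(X))$. As with tickets,
a job contributes to $w(X)$ in $O(\log h)$ steps, so the total loss is $o(\OPT)$. After
the step, the slots in $I$ with stamps at most $d$ have $O(\log h)$ stamps, and hence few
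lengths. Those that survive to the end form the demand list of $I$.

\begin{proof}[Proof of Proposition~\ref{prop:witness}]
Remove all bins on which no surviving job depends. Consider a bin created at a region
$I$ from slots with market $I$. Enter it, with zone $I$, in the credit lists on the path
from just below the host to the common opening node of its slots. A node sees such bins
from $O(cg)$ markets, so they are of few kinds. Enter each ticket of a block $v$ in the
credit lists of the nodes with home $v$ on its holder's path.

We describe an integral packing at each node. A bin that is merely passed on enters its
own duplicate, in single mode. A demand bin that is absorbed at a child region enters the
new bin there. At an opening node, each slot in a bin is replaced by the released copy or
by the tickets derived from it. A single bin becomes shared if its slot was cut into wide
tickets. At the end of a level, each ticket similarly receives a released copy or the
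tickets derived from it. In all cases the item's zone contains the receiver's zone. The
demand bins of a cell are disjoint slots in that cell.

Distinct bins of a list serve disjoint sets of jobs, so all multiplicities are at most
$n$. Round each multiplicity $m$ down to the largest permitted value $m'$. Then
$\lfloor(1+\gamma)m'\rfloor\ge m$, so there are no more items and no fewer receivers than
before. The labeling is valid, and it outputs the chosen copy of every surviving job.
\end{proof}

\section{Sampling a labeling with limited memory}\label{sec:sampling}
Call the labeling of Proposition~\ref{prop:witness} the \emph{witness}, and guess a power
of two $V$ such that its coverage lies in $[V/2,V]$. Increase $b=(\log h)^{O(1)}$ if
necessary, so that $b$ is an integer, $b\ge\log H$, and $w(J_0)\le2^bV$. For a copy
$\kappa$ of $j$, write $w_\kappa=w_j$ and $t_\kappa=t_j$.

\begin{proposition}\label{prop:sample}
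In polynomial time, given polynomially many guesses, one can sample a valid labeling with
outputs whose expected coverage for the correct guess is at least $3/4-O(\eps)$ times
that of the witness.
\end{proposition}

\subsection{Scales and records}
Put $K=\eps^{-4}$ and $D=K(K+1)$. We use scales $s_0,\dots,s_D$, each dividing the next,
with
\[
 b\le s_0,\qquad s_r\ge s_{r-1}^4,\qquad s_D\le b^{O(1)}.
\]
Pad the tree with paths of $b^{O(1)}$ dummy nodes above the root and below the leaves,
and measure depth in the padded tree. Divide the depths into consecutive
\emph{$r$-bands} of length $s_r$. An \emph{$r$-segment} is a downward path whose depths
form an $r$-band. The $r$-band of a copy $\kappa$ is the one containing $t_\kappa$, and
its $r$-segment is the part of its path in that band.

For $r\ge1$, a \emph{note} on an $r$-segment marks at most $s_r/s_{r-1}^2$ of its depths.
It also states a number $\Omega$, which is zero or a power of two in $[1,2V]$. A note takes
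$O(bs_r/s_{r-1}^2)$ bits.

\begin{lemma}[Scales]\label{lem:scales}
One of $b^{O(1)}$ explicit choices of scales and padding has the following property. After
discarding an $O(\eps)$ fraction of the witness's weight, we can choose all notes, and color
each selected copy \emph{near}, \emph{marked}, or \emph{diffuse}, so that the following hold
for all $r\ge1$.
\begin{enumerate}[label=(\alph*)]
\item The $(r-1)$-band of a selected copy is not the last one in its $r$-band.
\item A near copy is released in its $0$-segment. Any other selected copy is released below
its $D$-segment.
\item The note on the $r$-segment of a marked copy $\kappa$ marks $t_\kappa$. The note on the
$r$-segment of a diffuse copy $\kappa$ does not.
\item For an $r$-segment with last node $z$ and number $\Omega$, and for each depth $t$ in it,
the diffuse copies $\kappa$ passing through $z$ with $t_\kappa=t$ weigh at most
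$s_0\Omega/s_r$.
\item The numbers $\Omega$ of all $r$-segments sum to at most $2V$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:scales}. From now on, the note on a segment is part of the
label of its last node. Notes have no effect on validity.

Group the scales $1,\dots,D$ into $K$ \emph{stages}. For $1\le a\le K$ and $0\le q\le K$, write
$(a,q)$ for the index $(a-1)(K+1)+q+1$. A \emph{stage-$a$ band} is an $(a,K)$-band. The
\emph{record} of a segment is the following function of its labels.
\begin{itemize}
\item The record of an $(a,0)$-segment is its last label.
\item For $q\ge1$, the record of an $(a,q)$-segment consists of the records of all its
$(a,q-1)$-subsegments, together with all labels of those subsegments that contain a depth marked
by the note of the $(a,q)$-segment.
\end{itemize}
A record always includes the last label. Let $s=s_{(a,K)}$ and $s_*=s_{(a,0)-1}$. For any $q$,
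the records of the $(a,q)$-segments along a path through one stage-$a$ band take
\begin{equation}\label{eq:bits}
 O(bs/s_*^2)\ \text{bits},
\end{equation}
apart from notes of higher stages in the final label. Indeed, the notes of each scale from
$(a,0)$ to $(a,K)$ obey this bound, and so do the remaining contents of the last labels of the
$(a,0)$-segments. The marked subsegments at scale $r=(a,q)$ add $O(bs/s_{r-1})$ bits, and
$s_{r-1}\ge s_*^4$. All notes on a root--leaf path take $O(Hb/s_0^2)$ bits. Consequently, all
records on such a path take $O(H)$ bits.

\subsection{The relaxation}
A \emph{view} is a set of variables along one root--leaf path, consisting of any records and at
most $3s_D$ labels. There are $2^{O(H)}$ views, and each has $2^{O(H)}$ assignments.

The linear program has a distribution $\psi_S$ on the assignments of each view $S$. These
distributions agree on common variables. In their supports, adjacent labels are compatible, and
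a record has the correct value whenever all labels of its segment are present. If $S$ contains the
label of $u$, then each assignment $\alpha$ also has three nonnegative vectors, one per color.
Their sum lies in $\psi_S(\alpha)$ times the output polytope of that label. These vectors represent
the output at $u$ times the indicator of $\alpha$, and they too are consistent under
marginalization.

Let $S$ be a view on the path of $\kappa$ with fewer than $3s_D$ labels. Add to $S$ the label of one
node of that path, sum the output for $\kappa$ over the extensions of $\alpha$, and then sum over the
nodes. Dividing by $\psi_S(\alpha)$ defines $\pE[X_\kappa\mid\alpha]$. We define it likewise for the
colored parts $X_\kappa=X^{\rm n}_\kappa+X^{\rm m}_\kappa+X^{\rm d}_\kappa$. We impose
\begin{equation}\label{eq:once}
 \pE[X_\kappa\mid\alpha]\le1,\qquad \pE[X_{j^-}+X_{j^+}\mid\alpha]\le1,
\end{equation}
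the latter for views on the common part of the two paths. We also impose the conditions of
Lemma~\ref{lem:scales}. Conditions (a) and (b) set outputs to zero. Conditions (c) and (d) are imposed
in conditional expectation, given any assignment that includes the label carrying the note; for (d), the
view lies on the path to $z$. Condition (e) is imposed in expectation. All constraints are linear after
multiplication by $\psi_S(\alpha)$.

Put $y_j=\pE[X_{j^-}+X_{j^+}]$, and maximize $\Phi=\sum_jw_jy_j$. The program has polynomial size.
By Lemma~\ref{lem:scales}, $\Phi$ is at least $1-O(\eps)$ times the coverage of the witness. In
particular, $V=O(\Phi)$.

For a fixed copy $\kappa$, one view contains all records on its path and all labels of its $D$-segment.
This view is an ordinary probability space, on which the conditional mean of $X_\kappa$ is a random
variable in $[0,1]$. All conditional expectations $\pE$ used below for $\kappa$ live in this space. We
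write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product.

\subsection{Random tiles}
For every $a$, give each stage-$a$ band an independent coin, which succeeds with probability $1/a$, and an
independent uniform number $q\in\{1,\dots,K\}$. A stage band is \emph{active} if its coin succeeds and the
coins of all larger stage bands containing it fail. Each depth lies in exactly one active band, whose stage
is uniform in $\{1,\dots,K\}$. Divide an active stage-$a$ band with number $q$ into its $(a,q)$-bands, which
we call \emph{tiles}.

Fix the tiling, and sample the labels from the top down. The \emph{memory} at a node consists of the records of
the earlier tiles on its path and the labels of its ancestors in its own tile. Draw the node's label from the LP
distribution conditioned on the memory, using fresh randomness. Its output is the LP's conditional mean output
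given the memory and this label, which lies in the output polytope.

The memory includes the parent's label, so the labeling is valid. By induction, the memory and label of each node
have their LP distribution. Records are never forgotten. Hence, given the labels through the end of a tile, the
expected later output for a copy equals its LP expectation given the records so far.

For a copy $\kappa$, consider the tile containing $t_\kappa$. Let $C$ be the records of the earlier tiles on its
path, $Z$ the labels on its path in this tile, and $R$ the record of $Z$. Define
\[
 \eta_\kappa=\bigl\|\pE[X^{\rm m}_\kappa\mid C,Z]-\pE[X^{\rm m}_\kappa\mid C,R]\bigr\|^2
 +\bigl\|\pE[X^{\rm d}_\kappa\mid C,R]-\pE[X^{\rm d}_\kappa\mid C]\bigr\|^2 .
\]
The next lemma says that the record retains almost everything the tile knows about a marked output, and almost
nothing about a diffuse output.

\begin{lemma}[Forgetting]\label{lem:forget}
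Over the random tiling, $\E\sum_\kappa w_\kappa\eta_\kappa\le\Phi/K+o(V)$.
\end{lemma}
\begin{proof}
For each stage $a$, let $C_a$ be the records on the path of $\kappa$ of the tiles that would precede its stage-$a$
band if that band were active. These tiles depend only on the coins and numbers of bands not containing $t_\kappa$.
For $a'<a$, the variables $C_{a'}$ include $C_a$.

\paragraph{Marked outputs.}
Fix the active stage $a$ and all random choices except the number $q$ of the active band of $\kappa$. For
$0\le q\le K$, let $G_q$ consist of $C_a$, the records of the $(a,q)$-segments in this band that precede the
$(a,q)$-segment of $\kappa$, and the labels of that segment. Then $G_q$ determines $G_{q-1}$. Therefore
$Y_q=\pE[X^{\rm m}_\kappa\mid G_q]$ is a martingale in $[0,1]$, and
\[
 \sum_{q=1}^K\|Y_q-Y_{q-1}\|^2\le\pE X^{\rm m}_\kappa .
\]
If the band has number $q$, then $(C,Z)=G_q$. Let $\chi$ indicate that the note on the $(a,q)$-segment of $\kappa$
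marks $t_\kappa$. The record $R$ determines $\chi$, and when $\chi=1$ the pair $(C,R)$ determines $G_{q-1}$. So
$\chi Y_{q-1}$ is a function of $(C,R)$. Moreover, $Y_q=\chi Y_q$ by (c). Conditional expectation is an orthogonal
projection, so the first term of $\eta_\kappa$ is at most
$\|Y_q-\chi Y_{q-1}\|^2\le\|Y_q-Y_{q-1}\|^2$. Its average over $q$ is at most $\pE X^{\rm m}_\kappa/K$.

\paragraph{Diffuse outputs.}
Let $P_a$ be the records on the path of $\kappa$ of all tiles that its stage-$a$ band would have if it were active. Put
\[
 U_{\kappa,a}=\pE[X^{\rm d}_\kappa\mid C_a,P_a],\qquad
 f_{\kappa,a}=U_{\kappa,a}-\pE[X^{\rm d}_\kappa\mid C_a].
\]
If stage $a$ is active, then $C_a\subseteq C\subseteq(C,R)\subseteq(C_a,P_a)$. The second term of $\eta_\kappa$ is then at
most $\|f_{\kappa,a}\|^2$. The active stage is uniform and independent of the choices that define the $f_{\kappa,a}$.

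Let $Y$ be the conditional mean of $X^{\rm d}_\kappa$ on the whole probability space of $\kappa$. Then
$\|f_{\kappa,a}\|^2=\langle f_{\kappa,a},Y\rangle$. Expanding $\|Y-\sum_af_{\kappa,a}\|^2\ge0$ gives
\[
 \sum_a\|f_{\kappa,a}\|^2\le\pE X^{\rm d}_\kappa+2\sum_{a>a'}\langle f_{\kappa,a},f_{\kappa,a'}\rangle .
\]
For $a>a'$, the variable $f_{\kappa,a'}$ has mean zero given $C_a$. It thus remains to show that
\begin{equation}\label{eq:cross}
 \E\sum_\kappa w_\kappa\langle U_{\kappa,a},f_{\kappa,a'}\rangle\le o(V)\qquad(a>a').
\end{equation}

\paragraph{Different stages are almost independent.}
Fix an $(a,K)$-segment, and consider the copies whose $(a,K)$-segment it is. They share $C_a$ and $P_a$. Use $s$ and $s_*$ as
in~\eqref{eq:bits}. By (a), we may assume that the final label carries no note of a higher stage, so $P_a$ has
$B=O(bs/s_*^2)$ bits. Fix all random choices of the tiling except those of the smaller stage bands inside this band. Also fix
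values $\zeta$ of $C_a$ and $\pi$ of $P_a$. The latter determines the number $\Omega$ of the segment. Put
$\Lambda=-\ln\Pr(\pi\mid\zeta)$.

The smaller stage bands define the tiling that would be used if this band were inactive. For such a band $\beta$, let $P_\beta$
be the records of its tiles along our segment, and let $C_\beta$ be the preceding records, both as they would be if $\beta$ were
active. Define
\[
 k(\beta)=\pE\Bigl[D_{\rm KL}\bigl(\operatorname{law}(P_\beta\mid C_\beta,\pi)\,\big\|\,
 \operatorname{law}(P_\beta\mid C_\beta)\bigr)\Bigm|\zeta,\pi\Bigr].
\]
By the chain rule, the sum of $k(\beta)$ over the active bands of this finer tiling is the divergence between the laws of all their
records given $(\zeta,\pi)$ and given $\zeta$. It is at most $\Lambda$, because the likelihood ratio is at most $e^\Lambda$. In the finer
tiling, a stage-$a'$ band $\beta$ is active with probability $1/(a-1)$, independently of $k(\beta)$. Hence
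\[
 \E\sum_{\beta\text{ of stage }a'}k(\beta)\le K\Lambda .
\]

Suppose that $t_\kappa$ lies in the stage-$a'$ band $\beta$. Given $C_\beta$, the variable $f_{\kappa,a'}$ is a function of $P_\beta$ with mean
zero and with values in an interval of length one. Pinsker's inequality and concavity give
$\pE[f_{\kappa,a'}\mid\zeta,\pi]\le\sqrt{k(\beta)}$. Let $s'\le s_*$ be the length of $\beta$. By (d), the sum of
$w_\kappa U_{\kappa,a}$ over our copies with $t_\kappa\in\beta$ is at most $s's_0\Omega/s$. There are $s/s'$ such bands. By
Cauchy--Schwarz, the contribution of our copies to~\eqref{eq:cross}, conditioned on $(\zeta,\pi)$, is at most
\[
 \frac{s's_0\Omega}{s}\,\E\sum_\beta\sqrt{k(\beta)}\le s_0\Omega\sqrt{Ks_*\Lambda/s}.
\]
If $\Lambda\le B+b$, this is $O(s_0\sqrt{b/s_*})\,\Omega=o(\Omega)$, since $a\ge2$ implies $s_*\ge s_0^4$, and $s_0\ge b\ge\log H$. By (e),
these contributions sum to $o(V)$ over all segments. The values $\pi$ with $\Lambda>B+b$ have total probability at most $e^{-b}$. They contribute
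at most $2w(J_0)e^{-b}=o(V)$ over all segments. This proves~\eqref{eq:cross}.
\end{proof}

\subsection{Bounding the duplicates}
\begin{proof}[Proof of Proposition~\ref{prop:sample}]
Fix the tiling and a job $j$, and put $\eta_j=\eta_{j^-}+\eta_{j^+}$. The two copies have the same earlier records $C$. Let $F$ consist of $C$ and
the labels on their common path in the tile of $t_j$. Given $F$, the sampled outputs $X_{j^-}$ and $X_{j^+}$ are independent. For each sign, define
\[
 A^\pm=\pE[X^{\rm n}_{j^\pm}+X^{\rm m}_{j^\pm}\mid F],\qquad
 a^\pm=\E[A^\pm\mid C],\qquad
 \phi^\pm=\pE[X^{\rm d}_{j^\pm}\mid C].
\]

Fix one copy and omit its sign. By (b), near outputs occur within the tile and all other outputs occur below it. Given $(C,Z)$, the expected sampled
output is therefore $\xi+\xi'$, where
\[
 \xi=X^{\rm n}+\pE[X^{\rm m}\mid C,R],\qquad \xi'=\pE[X^{\rm d}\mid C,R].
\]
Near outputs are sampled with $F$ in memory, so $\E[X^{\rm n}\mid F]=\pE[X^{\rm n}\mid F]$. Since $(C,Z)$ determines $F$, we get
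\begin{equation}\label{eq:close}
 \bigl\|\E[X\mid F]-A-\phi\bigr\|\le2\sqrt{\eta_j}.
\end{equation}
We also have $\xi\xi'=0$ almost surely. Indeed, a copy released in the tile has no later output, and by (c) the note in $R$ excludes either the marked or
the diffuse color. As $\E[\xi\mid C]=a$ and $\|\xi\|^2\le y_j$, it follows that
\begin{equation}\label{eq:exclusive}
 \E[a\phi]=\E[\xi(\phi-\xi')]\le\sqrt{y_j\eta_j}.
\end{equation}

Now consider both copies, and put $Y=a^-+\phi^-+a^++\phi^+$, so that $\E Y=y_j$. By~\eqref{eq:once}, we have $Y\le1$ and $A^-+A^+\le1$. We claim that
\begin{equation}\label{eq:quarter}
 \E[A^-A^+\mid C]+a^-\phi^++\phi^-a^++\phi^-\phi^+
 \le\Bigl(\frac14+\eps\Bigr)Y+\frac{a^-\phi^-+a^+\phi^+}{\eps}.
\end{equation}
Recall that $xy\le(x+y)/4$ for nonnegative $x,y$ with $x+y\le1$. If $\phi^-,\phi^+\le\eps$, the first term on the left is at most $Y/4$ and the other three
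sum to at most $\eps Y$. If $\phi^->\eps$, the first term is at most $a^-\le a^-\phi^-/\eps$, and the other three sum to at most
$(a^-+\phi^-)(a^++\phi^+)\le Y/4$. The case $\phi^+>\eps$ is symmetric.

The left side of~\eqref{eq:quarter} equals $\E[(A^-+\phi^-)(A^++\phi^+)\mid C]$. Both $\E[X\mid F]$ and $A+\phi$ have norm at most $2\sqrt{y_j}$. Combining
\eqref{eq:close}--\eqref{eq:quarter} gives
\[
 \E[X_{j^-}X_{j^+}]\le\Bigl(\frac14+\eps\Bigr)y_j+\frac{10}{\eps}\sqrt{y_j\eta_j}.
\]
Sum with weights $w_j$ and average over the tiling. By Cauchy--Schwarz and Lemma~\ref{lem:forget}, the last terms contribute at most
\[
 \frac{10}{\eps}\sqrt{\Phi\bigl(\eps^4\Phi+o(V)\bigr)}=(10\eps+o(1))\Phi .
\]
Sampling preserves $\E[X_{j^-}+X_{j^+}]=y_j$. The expected coverage~\eqref{eq:coverage} is therefore at least $(3/4-O(\eps))\Phi$.
\end{proof}

\section{The algorithm and its guarantee}\label{sec:algorithm}
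\begin{proof}[Proof of Theorem~\ref{thm:main}]
Try every candidate of Lemma~\ref{lem:pre}, every power of two $V$ between $1$ and $2w(J)$, and every choice in Lemma~\ref{lem:scales}. In each case enumerate the
labels, solve the relaxation, sample a labeling, and apply Lemma~\ref{lem:realize}. Return the heaviest schedule found. Every outcome is feasible. For the correct
guesses, Propositions~\ref{prop:witness} and~\ref{prop:sample} and Lemma~\ref{lem:realize} give expected weight $(3/4-O(\eps))\OPT$. Rescaling $\eps$ gives the stated
factor.

The tree and the relaxation have size $2^{O(H)}\poly(n)=n^{O_\eps(1)}$. All time points, lengths, and coefficients are rational numbers of polynomial encoding length,
and no step enumerates the time horizon. There are polynomially many random draws, each from an explicit rational distribution. Each can be simulated within its
support, with exponentially small error in total variation, from polynomially many random bits. This changes the expected weight by $o(\OPT)$.
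\end{proof}

\appendix
\section{Proof of the preprocessing lemma}\label{app:pre}
\subsection{The time tree}
For each class separately, run the greedy algorithm that repeatedly appends an unused job with the earliest feasible completion. Each run selects weight at most $\OPT$. If
a job is not selected and $[s,s')$ is a feasible execution of it, then its class has a greedy completion in $(s,s']$. Otherwise this execution would have been a better choice
after the last completion at or before $s$.

For every selected job $j$, place mass $w_j$ at $r_j$, at $d_j$, and half a unit before its greedy completion. Let $\mu_0=O(h)\OPT$ be the total mass. Start from an interval that
contains all windows in its interior, and split each node at a median of the mass in its interior. The interior of a node $u$ then has mass at most $\mu(u)$. The $g$ candidates use
$g$ consecutive depths $H$, beginning just above $\max\{h,\log\mu_0\}$.

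Fix an optimal schedule with integral start times. It has the following property.
\begin{quote}
$(\ast)$ Among the jobs that run inside a node $u$, those that were not selected or do not span $u$ have total weight at most $\mu(u)$.
\end{quote}
Indeed, the execution of an unselected job contains a completion mass of its class in its interior. A selected job that runs in $u$ without spanning it has a window endpoint in the
interior of $u$.

\subsection{Bridges and boxes}
Delete the jobs whose weight lies in $(\gamma\mu(v),\mu(v)/\gamma)$ for some block $v$ other than the root. A job is deleted for at most $2\log(1/\gamma)=\eps g$ candidates. Fix a candidate
for which the loss is at most $\eps\OPT$.

Declare the root open and proceed downward. In an open block $v$, consider the jobs whose execution crosses a boundary between two sub-blocks $z$. Delete those of weight at most $\gamma\mu(z)$;
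this costs at most $\gamma\mu_0$ per level. The others are \emph{bridges}, and each weighs at least $\mu(z)/\gamma$. Close every sub-block that meets a bridge, together with the blocks below it,
and declare the other sub-blocks open. In each closed sub-block, delete the jobs that run inside it without spanning it. By $(\ast)$, this costs at most $2\gamma$ times the weight of the bridges.
The part of a closed sub-block not covered by bridges is a \emph{box}. Every job in an open leaf spans that leaf, since $\mu<1$ there; we make the leaf a cell.

In each open block, delete every $(1/\eps)$-th bridge, with the cheapest offset. The remaining bridges join the closed sub-blocks into \emph{pieces}. A piece is a union of consecutive sub-blocks
and has at most $1/\eps$ bridges and $1/\eps$ boxes.

\subsection{Jobs that span a node}
Call a scheduled job \emph{pooled} if it spans a node containing its execution, and let $u(j)$ be the highest such node. The \emph{pool} of a node $u$ and a class consists of all input jobs of that
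class that span $u$ but not its parent. A job belongs to at most $2H$ pools. For a class of weight $\omega\le\mu(u)$, shortlist the $\lceil\mu(u)/(\gamma\omega)\rceil$ shortest jobs of the pool, or the
whole pool if it is smaller. Let $J_1$ contain all selected and all shortlisted jobs. Then $w(J_1)\le h^{O(1)}\OPT$.

While possible, replace a pooled job $j\notin J_1$ by an unscheduled job from the shortlist of $u(j)$ and its class. Suppose that pooled jobs outside $J_1$ remain for some node $u$ and class. By $(\ast)$,
they weigh at most $\mu(u)$. The shortlist is then full and entirely scheduled, and it weighs at least $\mu(u)/\gamma$. So all these remaining jobs can be deleted at a total cost of $2\gamma H\,\OPT$.

For each node $u$ and class, apply Lemma~\ref{lem:quantile} to the pooled jobs with $u(j)=u$, taking $P$ to be the part of the pool in $J_1$. With a sufficiently large moderate number of quantiles, the loss is
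$o(\OPT)$. Shorten the slots to the rounded lengths. The pooled slots in the pieces of a block $v$ now have lengths in a moderate set $\Theta'(v)$ that is computable from the input.

In each box, sort the slots by nonincreasing length and delete every $(1/\eps)$-th one, with the cheapest offset. Make each slot before the first deleted slot a cell; if nothing is deleted, this covers all slots.
Otherwise let $\theta$ be the length of the first deleted slot, and let $\Lambda\le n\theta$ be the total length of the slots from that one on. The surviving slots among them have total length at most
$(1-\eps)\Lambda$. Put them into one cell of length $\theta(1+\eps)^i\in[(1-\eps)\Lambda,\Lambda]$. Also make the slot of each bridge a cell. Every piece now has $O(\eps^{-2})$ cells. Those holding pooled jobs have
lengths in the moderate set
\[
 \Theta''(v)=\{\theta(1+\eps)^i:\theta\in\Theta'(v),\ 0\le i\le\log_{1+\eps}n\}.
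\]

\subsection{The remaining bridges and the time points}
Call a job \emph{eligible} for $v$ if it weighs at most $\mu(v)$, $v$ owns one of its copies, and no sub-block of $v$ owns both. By $(\ast)$, every bridge of $v$ that is not pooled is eligible. For a time $s$ and a class,
list the $\lceil2^g/\gamma\rceil$ eligible jobs of that class with the earliest feasible completions when started no earlier than $s$, or all such jobs if there are fewer.

Initialize $\cT(v)$ with the endpoints of $v$ and of its sub-blocks. Then repeat the following step $O(\eps^{-2})$ times. For every $s\in\cT(v)$, add the points $s+\theta$ with $\theta\in\Theta''(v)$, and the earliest start and
completion times, from $s$ on, of the jobs listed for $s$. The set stays moderate. Finally add the points of the higher blocks. Let $J_0$ consist of $J_1$ and all jobs listed in these steps. Then $w(J_0)\le h^{O(1)}\OPT$.

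Scan the cells of each piece from left to right. Let $s$ be the end of the preceding cell, or the left end of the piece. Shift a cell of pooled jobs left until it starts at $s$ or at the left end of the sub-block containing its
start. Its jobs span every sub-block that it meets, so they still span the cell. If a bridge that is not pooled is listed for $s$, run it as early as possible from $s$. If it is not listed, replace it by an unscheduled listed job of
its class, run in the same way; this job finishes no later. In both cases the new execution is the cell. If all listed jobs are scheduled, delete the bridge.

A block has fewer than $2^g$ bridges. The bridges of $v$ deleted in this scan therefore weigh at most $\gamma$ times the weight of the jobs that have a copy owned by $v$ and are scheduled at some time during the scans. The total loss is
$O(\gamma H)\OPT$. All cell endpoints now lie in $\cT(v)$, and all scheduled jobs belong to $J_0$.

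Assign the cells of a piece to the lowest node that contains the piece and lies strictly above the sub-blocks. A node receives at most two pieces. Let $I_u$ be $u$ minus the pieces assigned to its proper ancestors. Each such piece removes a
prefix or a suffix of $u$, so $I_u$ is an interval, and we have a layout.

Pooled jobs were replaced and permuted only within their pools. The other bridges did not span their open blocks, and they were replaced by jobs of equal weight. Hence $(\ast)$ implies (i). A job in a piece either spans a sub-block or is eligible,
which gives (ii). Together with the fact that jobs in open leaves span them, this shows that no leaf owns both copies of a scheduled job. Remove from $J_0$ all jobs whose two copies are owned by one leaf. \qed

\section{Choosing the scales}\label{app:scales}
We prove Lemma~\ref{lem:scales}. Let $\Gamma$ be an integer constant with $\Gamma\ge10D/\eps$, and put $I=\Gamma^{2\Gamma+2}$. Define $\sigma_0=b$ and $\sigma_{i+1}=\sigma_i^4$ for $i<2I$. Choose independently and uniformly
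\[
 \lambda\in\{\Gamma^2,\Gamma^4,\dots,\Gamma^{2\Gamma}\},\qquad i_0\in\{1,\dots,I\},
\]
and a number of dummy nodes above the root from $\{0,\dots,\sigma_{2I}-1\}$. Pad below the leaves so that the number of depths is a multiple of $\sigma_{2I}$. Put $i_r=i_0+r\lambda$ and $s_r=\sigma_{i_r}$. Draw a copy $\kappa$ selected by the witness, with
probability proportional to its weight. It suffices to show that we discard it with probability $O(\eps)$.

\paragraph{Positions.}
Discard $\kappa$ if the distance from depth $t_\kappa$ to its release lies in $(\sigma_{i_0-1},\sigma_{i_D}]$. This has probability at most $(D\lambda+1)/I\le\eps$. Also discard it if, for some $i\ge1$, the depth $t_\kappa$ is among the last $\sigma_{i-1}$ depths of
its band of length $\sigma_i$. This has probability $o(1)$. The remaining copies satisfy (a). Each is released in its $0$-segment, in which case we color it near, or below its $D$-segment.

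\paragraph{Concentration.}
Consider a segment of length $\sigma_i$ with last node $z$. For a depth $t$ in it, let $W(z,t)$ be the weight of the copies selected by the original witness that pass through $z$ and separate from their partners at depth $t$. Let $W_i(z)$ be the sum of $W(z,t)$ over
these $\sigma_i$ depths. Using the segment of $\kappa$, define
\[
 G_i=\sigma_i\,W(z,t_\kappa)/W_i(z)\le\sigma_i .
\]
Fix the padding, and let $i<i'$. Sum over the segments of length $\sigma_{i'}$, with last nodes $z'$, and over their subsegments of length $\sigma_i$, with last nodes $z$. If $W$ is the weight of the witness, then
\[
 \E\,\frac{G_i}{G_{i'}}\le\frac1W\sum_{z'}W_{i'}(z')\,\frac{\sigma_i}{\sigma_{i'}}
 \sum_{z:\,W_i(z)>0}\ \sum_t\frac{W(z,t)}{W_i(z)}\le1 .
\]
By Markov's inequality, $G_{i'}\ge G_i/\sigma_0$ for all $i<i'$, except with probability $o(1)$. Discard $\kappa$ otherwise.

Let $m(i)$ be the least $m\ge0$ with $\max_{i'\le i}G_{i'}\le\sigma_m$. This function is nondecreasing, and $m(i)\le i$. Color a remaining copy that is not near
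\begin{itemize}
\item diffuse if $m(i_D)\le i_0$, which implies $G_{i_r}\le s_0$ for all $r$;
\item marked if $m(i_r)\ge i_{r-1}+2$ for all $r\ge1$, which implies $G_{i_r}\ge s_{r-1}^4/\sigma_0\ge s_{r-1}^2$.
\end{itemize}
Discard it if neither case applies.

To bound the probability of this last event, fix the copy and the padding, and with them the function $m$. If neither case applies, then $m(i_D)>i_0$, and $i_r-m(i_r)\ge\lambda-1$ for some $r\ge1$. The intervals $[\lambda-1,\Gamma\lambda]$ for different $\lambda$ are disjoint. So for
each of the $2I$ possible indices $i$, at most one $\lambda$ has $i-m(i)$ in its interval. Each pair $(i_r,\lambda)$ has probability at most $1/(I\Gamma)$. Thus $i_r-m(i_r)\in[\lambda-1,\Gamma\lambda]$ holds for some $r$ with probability at most $2D/\Gamma$.

In the remaining case, $i_r-m(i_r)>\Gamma\lambda$ for some $r$. Then $m(i_0)<i_0-(\Gamma-D)\lambda$, and so $m(i_D)-m(i_0)>(\Gamma-D)\lambda$. For fixed $\lambda$, telescoping over $i_0$ gives $\E[m(i_D)-m(i_0)]\le2D\lambda$. This case therefore has probability at most $2D/(\Gamma-D)$. Both
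bounds are at most $\eps$.

\paragraph{The notes.}
For an $r$-segment with last node $z$, let $\Omega$ be $W_{i_r}(z)$ rounded up to a power of two, or zero if $W_{i_r}(z)=0$. Mark the depths $t$ with $W(z,t)>0$ and $s_rW(z,t)\ge s_{r-1}^2W_{i_r}(z)$. There are at most $s_r/s_{r-1}^2$ of them. The bounds on $G_{i_r}$ give (c) and (d). Each selected copy is
counted in exactly one $r$-segment, which gives (e). \qed

\end{document}
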